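\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\tr}{tr}
\newcommand{\N}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CC}{\mathbb{C}}
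\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\rgamma}{\mathsf{R}\Gamma}

\begin{document}

\title[Reciprocity laws for generalized Stark elements]{On explicit reciprocity laws for generalized Stark elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any totally complex number field, of degree $2g$. For $n\ge 2$ the leading term of its Dedekind zeta function at $1-n$ defines an element of the $g$-th exterior power of $K_{2n-1}(\mathcal{O}_K)\otimes\mathbb{Q}$. We compute the reductions of this element at auxiliary primes $q$ in terms of the polylogarithm of an abelian variety in characteristic $q$ on which $\mathcal{O}_K$ acts. Such varieties exist even if $K$ has no CM subfield. The formula is a higher rank analogue of the theorems that identify motivic zeta elements with the cyclotomic and elliptic elements of Soul\'e. We use it to interpolate generalized Stark elements $p$-adically, and to prove a $p$-adic class number formula at $s=1$ for every prime $p$ and every field that contains a CM field.
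\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and results}

Let $K$ be a number field and $n\ge 2$ an integer. By theorems of Borel \cite{Bo1,Bo2}, the leading term $\zeta_K^\ast(1-n)$ is the regulator of a unique element $\xi_n$ in the top exterior power of $K_{2n-1}(\cO_K)\otimes\QQ$. After the Euler factors at $p$ are removed, the $p$-adic realization of $\xi_n$ is the generalized Stark element $\eta_K(1-n)$ of Burns, Kurihara and Sano \cite{BKS}. These elements are expected to be the specializations of a single higher rank Euler system (see \cite{BKS,BBS}). Their definition is archimedean, however, and gives no information about their behaviour at finite places.

Over totally real fields, Burns and Sano \cite{BS} have constructed a higher rank Euler system from the Deligne-Ribet $p$-adic $L$-function, and Atsuta \cite{At} has refined their construction. What these systems are shown to interpolate are critical values. The relation with the non-critical elements is stated in \cite[Conj. 6.2]{BS} as a conjectural generalization of the Coleman-Ihara formula. For $K=\QQ$ this relation is accessible because $\eta_\QQ(1-n)$ has a second, purely \'etale, description: by work of Beilinson, Deligne, and Huber and Wildeshaus \cite{HW}, it is a moment of the Kummer classes of cyclotomic units. Work of Deninger \cite{De} and Kings \cite{Ki} gives a similar description, with elliptic units, for abelian extensions of imaginary quadratic fields. Both descriptions concern Euler systems of rank one.

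The aim of this article is to give an \'etale description of $\xi_n$ for every totally complex field $K$. We write $r=2g$ for the degree of $K$, $w$ for its number of roots of unity and $h_K$ for its class number.

The geometric input is an abelian variety $A$ of dimension $g$ over $\overline\FF_q$, with an action of $\cO_K$, whose formal group is a product of $g$ Lubin-Tate groups attached to distinct principal primes $\fq_1,\dots,\fq_g$. We call such a variety admissible. They exist for every totally complex $K$, because $K$ acts on suitable supersingular abelian varieties. Generators of the $\fq_i$ act on $A$ as partial Frobenius maps, and together with the fundamental units they generate a free abelian group of rank $2g-1$. This rank is exactly the degree of the polylogarithm class of $A$. After smoothing at a prime $\ell$, a cap product therefore produces a $\ZZ/p^m$-valued measure $\mu_\fa$ on the $p$-adic Tate module of $A\otimes\fa$, for each ideal class $\fa$. This Tate module also carries a natural norm form $\nu$. On the other hand, reduction modulo the primes $\fq_i$ and the \'etale Chern class define a map $\red_A:\bigwedge^gK_{2n-1}(\cO_K)\to\ZZ/p^m$.

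\begin{introthm}[Theorem \ref{erl}]\label{th1}
Let $K$ be totally complex, $n\ge 2$ and $\ell$ a prime. There are an integer $M\geq 1$ and an element $y$ of $\bigwedge^gK_{2n-1}(\cO_K)$ with image $\pm Mw\cdot\xi_n$ such that
$$(\ell^{rn}-1)\cdot\red_A(y)=M\cdot\sum_{\fa\in{\rm Cl}_K}\int\nu^{n-1}\,d\mu_\fa\quad\text{in }\ZZ/p^m$$
for every admissible $A$ of characteristic $q\neq\ell$ and every prime power $p^m$, prime to $\ell$, that divides $\N\fq_i^n-1$ for all $i$.
\end{introthm}

These congruences determine $\xi_n$ up to sign (Corollary \ref{determine}). The rational number by which $\zeta_K^\ast(1-n)$ differs from the Borel regulator is thus determined, up to sign, by geometry in positive characteristic.

The measures $\mu_\fa$ do not depend on $n$, so Theorem \ref{th1} relates elements of different weights. If $\tau=(\tau_1,\dots,\tau_g)$ are elements of $\Gal(\overline\QQ/K(\mu_{p^\infty}))$, then evaluation of cocycles gives a number $\eta_K(1-n)(\tau)\in\QQ_p$.

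\begin{introthm}[Theorem \ref{family}]\label{th2}
There are signs $\epsilon_n$, depending only on $K$ and $n$, such that for $\ell\neq p$ and all $\tau$ the numbers $\epsilon_n(\ell^{rn}-1)\cdot\eta_K(1-n)(\tau)$ are the $n$-th moments of a bounded measure on $\ZZ_p^\times$ in each of the following cases.
\begin{itemize}
\item[(i)] $K$ contains a CM field, $p$ is arbitrary and $n$ runs over all integers $n\geq 2$.
\item[(ii)] $K$ is totally complex, $p$ is unramified in $K$ and $n$ runs over odd integers $n\geq 3$.
\end{itemize}
\end{introthm}

From the point of view of \cite{BS}, the $p$-adic limit of $\eta_K(1-n)$ as $1-n$ tends to a positive integer $j$ should be computed by $\zeta_K^\ast(j)$. In case (i) we prove this for $j=1$, where the family can have a pole. Let $x=(x_1,\dots,x_g)$ be elements of norm one in $(\cO_K\otimes\ZZ_p)^\times$, and let $\tau_i\in G_K$ lift the image of $x_i$ under the reciprocity map. We write $R_p(x)$ for the $p$-adic regulator of the $r-1$ elements consisting of the $x_i$ and a system of fundamental units, and $D_K$ for the discriminant.

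\begin{introthm}[Theorem \ref{cnf}]\label{th3}
Let $K$ contain a CM field and let $p$ be any prime. As $n$ tends to $0$ in $\ZZ_p$ through positive multiples of $p-1$, one has
$$\lim\ \epsilon_n\, n\cdot\eta_K(1-n)(\tau)=\pm\,\frac{h_K\,R_p(x)}{w\sqrt{D_K}}\prod_{\fp\mid p}\left(1-\frac1{\N\fp}\right).$$
The limit is non-zero for some $x$ if and only if Leopoldt's conjecture holds for $K$ at $p$.
\end{introthm}

This is the counterpart for such fields of Colmez's residue formula for totally real fields \cite{Co}. The prime $p$ may be non-ordinary, ramified or equal to $2$. To our knowledge, results like Theorems \ref{th1}--\ref{th3} appear in the literature only for abelian extensions of $\QQ$ and of imaginary quadratic fields. The $p$-adic $L$-functions that Kings and Sprang \cite{KS,KS2} attach to totally imaginary fields are defined by interpolation of critical values, and $\zeta_K$ has none.

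The results have limits. We do not determine the signs or the integer $M$, we do not treat fields with real places, and we prove nothing at integers $j>1$. If $K$ has no CM subfield, our method misses the branch that contains $n=0$ (see Remark \ref{fail}).

Several ingredients are adapted from earlier work. Our Eisenstein class is an equivariant polylogarithm of the kind studied by Beilinson, Kings and Levin \cite{BKL}, Kings and Sprang \cite{KS}, and Sharifi and Venkatesh \cite{SV}. Its relation to the Euler class goes back to Sullivan \cite{Su}, and the computation of its constant term is modelled on Huber and Kings \cite{HK1}. The expectation that partial Frobenius maps should govern elements of higher rank comes from the plectic programme of Nekov\'a\v r and Scholl \cite{NS}. The archimedean computation is a variant of Borel's \cite{Bo2}, whose relevance to the Bloch-Kato conjecture was emphasized in \cite{HK2}. The main new point is that, in characteristic $q$, the Euler class is a product of $g$ \'etale Chern classes. A single homology class of $\GL_n(\cO_K[1/\ell])$ can then be evaluated both by Stokes's theorem and by the polylogarithm.

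The article is organized as follows. In \S\ref{sec eis} we construct the Eisenstein class, and in \S\ref{sec vol} we carry out the archimedean computation. Theorem \ref{th1} is proved in \S\ref{sec erl}, Theorem \ref{th2} in \S\ref{sec fam} and Theorem \ref{th3} in \S\ref{sec cnf}.

\subsection{General notation and conventions}\label{notation}

\subsubsection{}
From now on $K\subset\overline\QQ\subset\CC$ is totally complex of degree $r=2g$. We put $\cO:=\cO_K$ and $\cO_p:=\cO\otimes\ZZ_p$, and write $c$ for complex conjugation. We fix elements $\sigma_1,\dots,\sigma_g$ of $G_\QQ$ whose restrictions to $K$ represent the infinite places. If $K$ contains a CM field, we choose them to form a type induced from that field. The $\sigma_i$ identify $K_\RR:=K\otimes\RR$ with $\CC^g$, and so orient every $\cO$-lattice.

We fix an oriented $\ZZ$-basis $b_1,\dots,b_r$ of $\cO$, and write $\det_\cO$ for determinants with respect to it. We also fix fundamental units $u_1,\dots,u_{g-1}$ and write $E$ for the group that they generate.

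\subsubsection{}
Groups of matrices over $K$ are discrete. The fundamental class of an oriented Poincar\'e duality group $H$ is written $[H]$. The twist of a module $D$ by a character $\chi$ is $D(\chi)$. For a profinite set $T$ and a ring $R$ equal to $\ZZ/p^m$ or $\ZZ_p$, we write $R[[T]]$ for the module of $R$-valued measures on $T$, $\delta_x$ for the Dirac measure at $x$ and $\aug$ for the total mass. A sign $\pm$ never depends on the abelian variety or on the modulus $p^m$.

\subsubsection{}\label{spheres}
Fix a prime $\ell$ and an integer $n\ge 2$, and put $k:=(2n-1)g$. We recall that $K_{2n-1}(\cO)=K_{2n-1}(\cO[1/\ell])$ has rank $g$, that the even $K$-groups of $\cO[1/\ell]$ in positive degree are torsion, and that the Chern class gives an isomorphism
\begin{equation}\label{soule}
c_n:K_{2n-1}(\cO)\otimes\QQ_p\xrightarrow{\sim}H^1(\cO[1/p],\QQ_p(n))
\end{equation}
(see \cite{Bo1,So1,So2}). By the Milnor-Moore theorem, each class in $H_k(\GL_n(\cO[1/\ell]),\ZZ)$ has a non-zero multiple $C$ whose image in the homology of $B\GL(\cO[1/\ell])^+$ is a sum of Pontryagin products of spheres of odd dimension. We call such a class $C$ {\it spherical}, and fix an expression for it as such a sum. The terms that are products of $g$ spheres of dimension $2n-1$ then define an element
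$$y_C\in{\bigwedge}^gK_{2n-1}(\cO).$$

\section{Eisenstein classes in positive characteristic}\label{sec eis}

In this section we construct the measures $\mu_\fa$ and relate them to \'etale Chern classes. The main results are Propositions \ref{constant} and \ref{euler}.

\subsection{Admissible abelian varieties}

\begin{definition}
Let $q$ be a prime that is unramified in $K$. An {\it admissible abelian variety} of characteristic $q$ is an abelian variety $A$ of dimension $g$ over $\overline\FF_q$ with an action of $\cO$, together with elements $\pi_1,\dots,\pi_g$ of $\cO$ that generate distinct primes $\fq_i$ above $q$, such that each $q$-divisible group $A[\fq_i^\infty]$ has dimension one. We write $\Pi$ for the free abelian group generated by the $\pi_i$, and put $\FF_i:=\cO/\fq_i$.
\end{definition}

The group $A[\fq_i^\infty]$ has height $[K_{\fq_i}:\QQ_q]$ and an action of $\cO_{\fq_i}$. It is therefore isoclinic, and so connected. It follows that $\pi_i$ is a purely inseparable isogeny and that the formal group of $A$ is $\prod_iA[\fq_i^\infty]$. We embed $\FF_i$ in $\overline\FF_q$ by its action on the Lie algebra of $A[\fq_i^\infty]$. Then $A[\fq_i^\infty]$ is a formal $\cO_{\fq_i}$-module of height one. By Lubin-Tate theory, it has a model over $\FF_i$ on which $\pi_i$ acts as the Frobenius endomorphism.

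\begin{lemma}\label{exist}
Let $q$ be unramified in $K$, and assume that all primes of $K$ above $q$ are principal.
\begin{itemize}
\item[(i)] If these primes all have degree two, then there is an admissible $A$ of characteristic $q$.
\item[(ii)] If $K$ contains a CM field, $q$ splits completely in $K$ and $\mathfrak Q$ is a place of $\overline\QQ$ above $q$, then there is an admissible $A$ for which $\fq_i$ lies below $\sigma_i^{-1}\mathfrak Q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $A_0$ be a supersingular elliptic curve over $\overline\FF_q$. The local degrees of $K$ at $q$ and $\infty$ are all two, so $K$ splits the quaternion algebra $\End^0(A_0)$. Hence $K$ embeds in $\End^0(A_0^g)$, and $\cO$ acts on a variety $A$ isogenous to $A_0^g$. Each $A[\fq_i^\infty]$ has height two and slope $1/2$, and so has dimension one.

(ii) The torus $K_\RR/\cO$ is a CM abelian variety. It is defined over $\overline\QQ$ and has good reduction $A$ at $\mathfrak Q$. The ring $\cO$ acts on ${\rm Lie}(A)$ through the reductions of the $\sigma_i$, and their kernels are the distinct primes $\fq_i$.
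\end{proof}

For the rest of this section we fix an admissible $A$ and a prime $p$ such that $p$, $q$ and $\ell$ are distinct, and we put $R:=\ZZ/p^m$. We trivialize Tate twists by choosing a generator of $\ZZ_p(1)$ over $\overline\FF_q$. The trace map then orients the $p$-adic Tate module of every abelian variety over $\overline\FF_q$, in such a way that the determinant of an isogeny is its degree.

\subsection{The Eisenstein class}\label{construction}

Let $L$ be a projective $\cO$-module of finite positive rank. We put $X:=A\otimes_\cO L$, $d:=\dim X$ and $T:=T_pX$. Let $\widehat X$ be the perfection of the inverse limit of copies of $X$ under multiplication by $\ell$. With $G:=\GL(L[1/\ell])$, the group $G\times\Pi$ acts on $\widehat X$ by automorphisms. All actions on cohomology are by transport of structure. We write $\chi$ for the determinant of the action of $G\times\Pi$ on the $\ZZ_p$-module $T$, and $\psi$ for the character that agrees with $\chi$ on $\Pi$ and is trivial on $G$.

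The rational Tate module $V:=V_\ell X$ is an increasing union of closed profinite subschemes of $\widehat X$. By purity, cohomology with supports in these subschemes is
$$\rgamma_V(\widehat X,R)=\cS[-2d],\qquad\cS:=C_c^\infty(V,R)(\psi^{-1}).$$
The twist arises because $G$ acts by \'etale maps, whereas $\pi_i$ has inseparable degree $\psi(\pi_i)$. There are equivariant maps
$$\textstyle\int:\cS\to R(\chi^{-1}),\qquad{\rm ev}:\cS\to R(\psi^{-1}),$$
given by the Haar integral for which $T_\ell X$ has volume one, and by evaluation at $0$. We put $\cS':=\ker\int$ and $\cS'':=\cS'\cap\ker{\rm ev}$. We shall use the function
$$\phi_L:=\ell^{2d}\,\mathbf 1_{\ell T_\ell X}-\mathbf 1_{T_\ell X}\in\cS'.$$

We need two cohomology classes. Let $X_{(0)}$ be the strict localization of $\widehat X$ at $0$. The map $\rgamma_0(X_{(0)},R)\to R$ that forgets supports is the {\it Euler class}
$$e\in H^{2d}(G\times\Pi,R(\psi)).$$
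Next, the continuous cohomology $H^i(T,\ZZ_p[[T]])$ vanishes for $i\ne 2d$, and the orientation of $T$ identifies it with $\ZZ_p$ for $i=2d$. Hence there is a unique class
$$\bt\in H^{2d}\big(T\rtimes\GL(T),\ZZ_p[[T]](\det)\big)$$
whose restriction to $T$ is $1$. The restriction of $\aug(\bt)$ to $T$ is the orientation class. We also write $\bt$ for the pullback to $G\times\Pi$ of its reduction modulo $p^m$.

Finally, let $\cL$ be the pro-sheaf $([p^j]_\ast R)_j$ on $\widehat X$, with the traces as transition maps. Its stalk at $0$ is $R[[T]]$. On $H^i(\widehat X,[p^j]_\ast R)=H^i(X,R)$ the transition map is multiplication by $p^{2d-i}$. Taking the derived inverse limit gives
\begin{equation}\label{log coh}
\rgamma(\widehat X,\cL)=R(\chi^{-1})[-2d].
\end{equation}
The equivariant generator of (\ref{log coh}) is the pullback of $\bt$, so restriction to the stalk at $0$ is the class $\bt$.

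\begin{proposition}\label{eis}
In the derived category of $R[G\times\Pi]$-modules there are canonical morphisms
$$\Eis:\cS''\to R[[T]][2d-1],\qquad\Eis':\cS'\to(R[[T]]/R\delta_0)[2d-1],$$
which agree on $\cS''$ and have the following properties.
\begin{itemize}
\item[(i)] The composite of $\Eis$ with the connecting map of $0\to\cS''\to\cS'\to R(\psi^{-1})\to0$ is $\pm e\cdot\delta_0$.
\item[(ii)] The composite of $\Eis'$ with the connecting map of $0\to\cS'\to\cS\to R(\chi^{-1})\to0$ is $\pm\bt$.
\item[(iii)] Let $H\subset G\times\Pi$ fix a function $\phi\in\cS''$, and let $Z$ be an $H$-stable closed subset of $\widehat X\setminus\{0\}$ that contains its support. Then the class of $\phi$ with supports in $Z$ is the residue of a unique equivariant class $\pol(\phi)\in H_H^{2d-1}(\widehat X\setminus Z,\cL(\psi))$, and
$$\Eis(\phi)=\pm\,0^\ast\pol(\phi)\quad\text{in }H^{2d-1}(H,R[[T]](\psi)).$$
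\end{itemize}
\end{proposition}

\begin{proof}
We work in the derived $\infty$-category, so that commutative squares induce maps on cones. Forgetting supports commutes with restriction to $X_{(0)}$. This gives a commutative square with upper row $\rgamma_V(\widehat X,\cL)\to\rgamma(\widehat X,\cL)$ and lower row $\rgamma_0(X_{(0)},\cL)\to R[[T]]$.

Since $V$ is uniquely $p$-divisible, $\cL$ has a canonical section over $V$, and its value at $0$ is $\delta_0$. Composing with this section and using (\ref{log coh}), we obtain a commutative square
\begin{equation}\label{square}
\begin{CD}
\cS[-2d]@>{\int}>>R(\chi^{-1})[-2d]\\
@V{\rm ev}VV@VV{\bt}V\\
R(\psi^{-1})[-2d]@>{e\cdot\delta_0}>>R[[T]].
\end{CD}
\end{equation}
The square factors $(\bt,-e\cdot\delta_0)$ through the cone of $(\int,{\rm ev})$, which is $\cS''[1-2d]$. This defines $\Eis$ and proves (i). Modulo $\delta_0$ the square factors $\bt$ through the cone of $\int$, which defines $\Eis'$ and proves (ii).

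In (iii) the class of $\phi$ has image $\int\phi=0$ in $H^{2d}_H(\widehat X,\cL(\psi))$, and $H^{2d-1}_H(\widehat X,\cL(\psi))$ vanishes by (\ref{log coh}). So $\pol(\phi)$ exists and is unique. It is the difference of two null-homotopies of the class of $\phi$ on $\widehat X\setminus Z$, one given by $\int\phi=0$ and the other by the support condition. The difference of their restrictions to $0$ is $\pm\Eis(\phi)$ by construction.
\end{proof}

\subsection{The measures}\label{measures}

Now let $L=\fa$ be an ideal, so that $2d=r$. We write $T_\fa$ for $T$ and $T_\fa^\times$ for the set of its generators over $\cO_p$. The {\it norm form} $\nu:T_\fa\to\ZZ_p$ is defined by
$$\nu(x):=\det(b_1x,\dots,b_rx).$$
It satisfies $\nu(ax)=\N(a)\nu(x)$ for $a\in\cO_p$.

The group $\cH:=E\times\Pi$ is free abelian of rank $r-1$, and on it $\psi$ is the norm. We may therefore define
$$\mu_\fa:=\Eis'(\phi_\fa)\cap[\cH]\in H_0\big(\cH,(R[[T_\fa]]/R\delta_0)(\psi)\big).$$
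The integral $\int f\,d\mu_\fa\in R$ is then defined for each locally constant function $f:T_\fa\to R$ such that
\begin{equation}\label{integrable}
f(0)=0\quad\text{and}\quad\N(a)f(ax)=f(x)\ \text{ for all }a\in\cH.
\end{equation}
For $n\geq 2$ the function $\nu^{n-1}$ satisfies (\ref{integrable}) provided that
\begin{equation}\label{modulus}
\N\fq_i^n\equiv1\pmod{p^m}\quad\text{for all }i.
\end{equation}

\begin{remark}
The function $\phi_\fa$ corresponds to the zero-cycle $\ell^r(0)-X[\ell]$. If $g=1$, then $\mu_\fa$ records the power residue symbols of the values, at $p$-power torsion points, of a theta function with this divisor. The moments of $\mu_\fa$ are then the reductions of Soul\'e's elliptic elements.
\end{remark}

\begin{lemma}\label{euler factor}
If $n\geq 2$ satisfies (\ref{modulus}), then
$$\sum_{\fa\in{\rm Cl}_K}\int_{T_\fa^\times}\nu^{n-1}d\mu_\fa=\prod_{\fp\mid p}(1-\N\fp^{n-1})\cdot\sum_{\fa\in{\rm Cl}_K}\int_{T_\fa}\nu^{n-1}d\mu_\fa.$$
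\end{lemma}

\begin{proof}
Let $\fb$ be a product of primes above $p$. The isogeny $A\otimes\fa\fb\to A\otimes\fa$ is \'etale, is bijective on $V$, and identifies $T_{\fa\fb}$ with $\fb T_\fa$. The direct image of $\cL$ under it is $\cL$. The square (\ref{square}) for $\fa\fb$ is therefore obtained from that for $\fa$ by restricting measures to $\fb T_\fa$, and so $\mu_{\fa\fb}$ is the restriction of $\mu_\fa$. The isogeny multiplies $\nu$ by $\N\fb$, whence
$$\int_{\fb T_\fa}\nu^{n-1}d\mu_\fa=\N\fb^{n-1}\int_{T_{\fa\fb}}\nu^{n-1}d\mu_{\fa\fb}.$$
The claim follows by inclusion and exclusion.
\end{proof}

\subsection{Constant terms}\label{parabolic}

For the rest of this section we take $L=\cO^n$ with $n\geq 2$ and assume (\ref{modulus}). The character $\psi$ attached to $L$ is then trivial modulo $p^m$. We write $\phi:=\phi_L$.

Let $L=L'\oplus L''$ be a decomposition in which $L'$ has rank $n-1$ or $1$. We write $P$ for the parabolic subgroup that stabilizes $KL'$, and put $U:=\Hom_\cO(L'',L')$. We embed $E$ in $\SL_n(\cO)$ by letting $u$ act as $u^{-1}$ on the summand of rank $n-1$ (on $L'$, if $n=2$) and as $u^{n-1}$ on the other summand. Then
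$$H_P:=U\rtimes E\subset\SL_n(\cO)$$
is an oriented Poincar\'e duality group of dimension $r(n-1)+g-1=k-1$.

Let $\gamma_P\in G$ act as $1$ on $L'$ and as $\ell$ on $L''$. Then $\gamma_P^{-1}H_P\gamma_P$ is a subgroup of $H_P$ of index
$$J:=\ell^{r(n-1)}.$$
The function $\phi_P:=\gamma_P\phi-\phi$ is therefore fixed by $H_P\times\Pi$. It vanishes on $V_\ell(A\otimes L')$, and so lies in $\cS''$.

\begin{proposition}\label{constant}
The value of $\aug(\Eis(\phi_P))$ on $[H_P\times\Pi]$ is
$$\pm(J-1)(n-1)^{g-1}\int\nu^{n-1}d\mu_\fa$$
if $L''$ is isomorphic to an ideal $\fa$, where the sign does not depend on $P$. It is zero if $L''$ has rank greater than one.
\end{proposition}

\begin{proof}
We mark objects attached to $L'$ and $L''$ by one and two primes. Let $f:\widehat X\to\widehat X''$ be the projection, and put $H:=H_P\times\Pi$. The argument for (\ref{log coh}) applies to the fibres of $f$. Since $\psi'\psi''$ is trivial modulo $p^m$, it gives an $H$-equivariant isomorphism of pro-objects
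\begin{equation}\label{push}
\mathsf Rf_\ast\cL\simeq\cL''(\psi'')[-2d'].
\end{equation}
The integral of $\phi_P$ along the fibres of $f$ is $\phi'':=[\ell]\phi_{L''}-\phi_{L''}$, where $[\ell]$ is the action of the scalar $\ell$.

The image $Z''$ of the support of $\phi_P$ does not contain $0$, so we may apply Proposition \ref{eis}(iii) with $Z=f^{-1}(Z'')$. By uniqueness, (\ref{push}) carries $\pol(\phi_P)$ to $\pol(\phi'')$. We restrict first to the fibre $\widehat X'$ of $f$ and then to $0$. This shows that $\aug(\Eis(\phi_P))$ is, up to sign, the image of $\Eis(\phi'')$ under the morphism
$$\lambda:R[[T'']](\psi'')[-2d']=\rgamma(\widehat X',\cL)\xrightarrow{0^\ast}R[[T]]\xrightarrow{\aug}R.$$

The class $\Eis(\phi'')$ is inflated from $H/U=E\times\Pi$, which has rank $r-1$. Its degree is $2d''-1$, so it vanishes if $L''$ has rank greater than one.

Suppose now that $L''=\fa$. Then $\Eis(\phi'')$ is inflated from a class of top degree. The required value is therefore $\pm\lambda_U(\Eis(\phi'')\cap[H/U])$, where
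$$\lambda_U:R[[T'']]\to H^{2d'}(U,R)=R$$
is induced by $\lambda$. The map $\lambda_U$ is continuous, because $\lambda$ is a morphism of pro-objects. We claim that $\lambda_U(\delta_x)=\nu(x)^{n-1}$ for $x\in T''$.

To see this, note that the restriction of $\cL$ to $\widehat X'$ corresponds to the representation $R[[T]]$ of $T'\times U$. The fibre $T_x$ of $T\to T''$ is stable under this group, and $(t,u)$ acts on it as translation by $t+ux$. The class that corresponds to $\delta_x$ is thus the pullback of $1\in H^{2d'}(T',R[[T_x]])$ along $(t,u)\mapsto t+ux$. Hence $\lambda_U(\delta_x)$ is the determinant of the map $U\otimes\ZZ_p\to T'$ that sends $u$ to $ux$. Write $L'=\bigoplus_{i=1}^{n-1}\fb_i\fa$ with integral ideals $\fb_i$, so that $U=\bigoplus\fb_i$. The inclusions $\fb_i\to\cO$ and $T_{\fb_i\fa}\to T_\fa$ both have determinant $\N\fb_i$. Each summand therefore contributes $\nu(x)$, which proves the claim.

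Finally, $H/U$ acts on $X''$ through a subgroup of index $(n-1)^{g-1}$ in $\cH$. The equivariance of $\Eis'$ then gives, modulo $\delta_0$,
$$\Eis(\phi'')\cap[H/U]=(n-1)^{g-1}([\ell]-1)\mu_\fa$$
in the $\cH$-coinvariants. Since $\nu(\ell x)^{n-1}=J\nu(x)^{n-1}$, the result follows.
\end{proof}

\subsection{The Euler class}

By (\ref{modulus}), evaluation at the Frobenius element identifies $H^1(\FF_i,R(n))$ with $R$. Composing with reduction modulo $\fq_i$ and the Chern class $c_n$, we obtain a homomorphism $\red_i:K_{2n-1}(\cO)\to R$. We define
$$\red_A:{\bigwedge}^gK_{2n-1}(\cO)\to R,\qquad y_1\wedge\dots\wedge y_g\mapsto\det(\red_i(y_j)).$$

\begin{proposition}\label{euler}
If $C\in H_k(G,\ZZ)$ is spherical, then $\langle e,C\times[\Pi]\rangle=\pm\red_A(y_C)$.
\end{proposition}

\begin{proof}
By purity, $e$ can be computed on the completed local ring of $X$ at $0$. The formal group of $X$ is the product of the groups $A[\fq_i^\infty]^n$, and the class of its origin is the product of the classes of their origins. Hence $e=e_1\cdots e_g$, where $e_i$ is the Euler class of $A[\fq_i^\infty]^n$.

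The group $G\times\Pi$ acts on this factor through $\GL_n(\cO_{\fq_i})\times\pi_i^\ZZ$. We use the Lubin-Tate model over $\FF_i$. The composite of $\pi_i$ with the Frobenius element of $\Gal(\overline\FF_q/\FF_i)$ is a power of the absolute Frobenius, which acts trivially on the \'etale topos. We may therefore replace the action of $\pi_i$ by the Galois action. Then $e_i$ is the pullback of the $\GL_n(\cO_{\fq_i})$-equivariant self-intersection class of the closed point of $\Spec\FF_i[[t_1,\dots,t_n]]$. By deformation to the normal cone, this is the top Chern class of the tangent representation. Thus
\begin{equation}\label{e chern}
e=\prod_{i=1}^gc_n(W_i\otimes\rho_i)=\prod_{i=1}^g\ \sum_{j=0}^nc_j(W_i)\,c_1(\rho_i)^{n-j}.
\end{equation}
Here $W_i$ is the standard representation of $G$ over $\FF_i$, and $\rho_i$ is the character by which the $\pi_{i'}$ with $i'\ne i$ act on $\FF_i$. The Chern classes are taken over $\FF_i$. In particular, $c_1(\rho_i)$ is pulled back from $\Pi$.

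The right hand side of (\ref{e chern}) makes sense on $B\GL(\cO[1/\ell])^+\times B\Pi$. We evaluate it on $S\times B\Pi$, where $S=\prod_aS^{2j_a-1}$ has dimension $k$ and is mapped to $B\GL(\cO[1/\ell])^+$ by the sum of elements $y_a\in K_{2j_a-1}(\cO[1/\ell])$. Let $s_a$ be the orientation class of the $a$-th sphere. Since $\FF_i$ has cohomological dimension one, the Whitney formula gives
$$c_j(W_i)|_S=\sum_{a:\,j_a=j}c_j(y_a\bmod\fq_i)\,s_a\qquad(j\geq1).$$
Each of the $g$ factors in (\ref{e chern}) therefore has degree at most $2n-1$ along $S$, and only the term $c_n(W_i)$ attains this degree. As $k=(2n-1)g$, the value is zero unless $S=(S^{2n-1})^g$. In that case it is $\pm\det(\red_i(y_a))$.
\end{proof}

\section{Generalized Stark elements and arithmetic volumes}\label{sec vol}

In this section we construct a chain on the symmetric space of $\SL_n(K_\RR)$ whose regulator is an explicit multiple of $\zeta_K^\ast(1-n)$. Nothing here depends on $A$.

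\subsection{Generalized Stark elements}

Let $\reg_i:K_{2n-1}(\cO)\to\RR$ be $2(2\pi\sqrt{-1})^{1-n}$ times the Chern class in real Deligne cohomology at $\sigma_i$. (For $n=1$ this would be $\log|\sigma_i(\cdot)|^2$.) We put $\reg(y_1\wedge\dots\wedge y_g):=\det(\reg_i(y_j))$. By \cite{Bo1,Bo2,Bu} there is a unique element
$$\xi_n\in{\bigwedge}^gK_{2n-1}(\cO)\otimes\QQ\quad\text{with}\quad\reg(\xi_n)=\zeta_K^\ast(1-n).$$

\begin{definition}
The {\it generalized Stark element} is
$$\eta_K(1-n):=\prod_{\fp\mid p}(1-\N\fp^{n-1})\cdot c_n(\xi_n)\in{\bigwedge}^gH^1(\cO[1/p],\QQ_p(n)).$$
\end{definition}

This is the element $\eta_{K,S}(1-n)$ of \cite[Def. 3.4]{BS}, up to a sign and a power of $2$ that come from the choice of a Betti basis. The power of $2$ does not depend on $n$.

\subsection{Invariant forms}

The bi-invariant form
$$\alpha_j:=\frac{(j-1)!^2}{(2\pi\sqrt{-1})^j(2j-1)!}\tr\big((Y^{-1}dY)^{2j-1}\big)$$
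on $\GL_n(\CC)$ represents the integral class that transgresses to $\pm c_j$. It vanishes if $j>n$, and $\alpha_2\cdots\alpha_n$ has integral $\pm1$ over ${\rm SU}(n)$.

Let $\cX$ be the product of $g$ copies of the space of positive definite Hermitian $n\times n$ matrices modulo scalars. For $j\geq2$ we write $a_{j,i}$ for the restriction of $2\pi\sqrt{-1}\,\alpha_j$ to the $i$-th factor, and we put
$$\omega_j:=a_{j,1}\wedge\dots\wedge a_{j,g}.$$
These forms are real and invariant under $\GL_n(K_\RR)$. Borel's regulator is twice Beilinson's \cite{Bu}. In our normalization this says that $a_{n,i}$ represents the restriction of the primitive stable class that induces $\pm\reg_i$. Hence
\begin{equation}\label{arch chern}
\langle\omega_n,C\rangle=\pm\reg(y_C)\quad\text{for every spherical class }C.
\end{equation}

We orient $\cX$ by $\omega_2\cdots\omega_n$. Integrals over arithmetic quotients are taken in the sense of orbifolds, so they are divided by the order of the generic stabilizer.

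\begin{lemma}\label{volume}
For every $\cO$-lattice $L$ in $K^n$, the integral of $\omega_2\cdots\omega_n$ over $\SL(L)\backslash\cX$ is
$$v_n:=\prod_{j=2}^n|\zeta_K^\ast(1-j)|.$$
\end{lemma}

\begin{proof}
Let $\Omega$ be a generator of the invariant top forms on $\SL_{n/\ZZ}$. For $|\Omega|$ the group ${\rm SU}(n)$ has volume $v:=\prod_{j=2}^n(2\pi)^j/(j-1)!$, so $|\alpha_2\cdots\alpha_n|=|\Omega|/v$. The map $(x,x')\mapsto(xx'^{-1},x')$ preserves $\Omega\wedge\Omega$. Hence, under $x\mapsto xx^\ast$, the measure $|\Omega\wedge\overline\Omega|$ on $\SL_n(\CC)$ is the product of $|\Omega|$ on the Hermitian matrices and $|\Omega|$ on ${\rm SU}(n)$.

Since $\SL_n$ has Tamagawa number one \cite{We}, the covolume of $\SL(L)$ in $\SL_n(K_\RR)$ is $|D_K|^{(n^2-1)/2}\prod_{j=2}^n\zeta_K(j)$. The integral is obtained by multiplying this by $((2\pi)^{n-1}/v^2)^g$, and so equals
$$\prod_{j=2}^n|D_K|^{j-\frac12}\left(\frac{(j-1)!^2}{(2\pi)^{2j-1}}\right)^g\zeta_K(j).$$
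By the functional equation (see \cite[Lem. 2.10]{BS}), the $j$-th factor is $|\zeta_K^\ast(1-j)|$.
\end{proof}

Let $\overline\cX$ be the Borel-Serre bordification of $\cX$ \cite{BoS}. It is a contractible manifold with corners on which $\GL_n(K)$ acts. Each parabolic subgroup $P$ defined over $K$ stabilizes a contractible face $e(P)$. A result similar to the next one is used by Brown \cite{Br} for $\GL_n(\ZZ)$.

\begin{lemma}\label{smooth}
For $j\geq2$ the form $a_{j,i}$ extends smoothly to $\overline\cX$. Its restriction to a face $e(P)$ is the sum of the corresponding forms for the blocks of the Levi quotient of $P$. In particular, it vanishes on $e(P)$ if all blocks have size less than $j$.
\end{lemma}

\begin{proof}
It suffices to consider the corner attached to the upper triangular subgroup. Write $Y=xx^\ast$ and $x=x_0\,{\rm diag}(s_1,\dots,s_n)$, where $x_0$ is upper triangular and the positive real numbers $s_a$ are the coordinates on the $\QQ$-split component. The corner is obtained by allowing $t_a:=s_{a+1}/s_a$ to vanish.

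The matrix $Y^{-1}dY$ is conjugate to $\Theta:=x^{-1}dx+(x^{-1}dx)^\ast$. For $a<b$ the entries of $\Theta$ in positions $(a,b)$ and $(b,a)$ are smooth forms multiplied by $t_a\cdots t_{b-1}$. The diagonal entries have logarithmic poles.

Fix $a$, and write $\Theta=D\,dt_a/t_a+\Theta'$, where the constant matrix $D$ is scalar on each of the diagonal blocks of sizes $a$ and $n-a$. The coefficient of $dt_a/t_a$ in $\tr(\Theta^{2j-1})$ is $(2j-1)\tr(D\Theta'^{2j-2})$. At $t_a=0$ the matrix $\Theta'$ is block diagonal, and a positive even power of a matrix of one-forms has trace zero. The coefficient therefore vanishes at $t_a=0$. As this holds for each $a$, the form is smooth, and its restriction to a face is as stated.
\end{proof}

\subsection{A relative cycle}\label{cycle}

Put $\Gamma:=\SL_n(\cO)$ and $G:=\GL_n(\cO[1/\ell])$. Let $F_\bullet$ be the complex of those singular chains on $EG\times\overline\cX$ whose projection to $\overline\cX$ is smooth. This is a free resolution of $\ZZ$ over $G$, and forms on $\overline\cX$ can be integrated over its elements.

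Let $\mathcal P$ be a set of representatives for the $\Gamma$-conjugacy classes of the parabolic subgroups considered in \S\ref{parabolic}. For each $P\in\mathcal P$ we fix a decomposition $\cO^n=L'\oplus L''$ as there. By Steinitz's theorem, the class of $L''$ gives a bijection from the set of $P\in\mathcal P$ for which $L''$ has rank one to ${\rm Cl}_K$.

The face $e(P)$ fibres over the symmetric space of the summand of rank $n-1$. The fibre is $U_\RR\times\RR^{g-1}$, and $H_P$ acts on it freely and cocompactly. The orientations of $\partial\overline\cX$ and of the base orient the fibre. This orientation agrees with that of $H_P$ up to a sign that depends only on the rank of $L'$, because the parabolic subgroups of each type are conjugate under the connected group $\SL_n(K_\RR)$. We choose a chain $z_P\in F_{k-1}$ that lies over $e(P)$, is a cycle modulo $H_P$, and represents the fundamental class for the orientation of the fibre.

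\begin{proposition}\label{chain}
There are an integer $M_0\geq1$ and a chain $\Sigma\in F_k$ such that $\partial\Sigma=M_0\sum_{P\in\mathcal P}z_P$ modulo $\Gamma$ and
$$\int_\Sigma\omega_n=\pm M_0\,w\,(n-1)^{g-1}\,\zeta_K^\ast(1-n).$$
\end{proposition}

\begin{proof}
Put $\omega':=\omega_2\cdots\omega_{n-1}$ and $v_1:=1$. Let $\beta$ be a $\Gamma$-invariant $(k-1)$-form on $\overline\cX$ whose restriction to each boundary face is closed. We apply Stokes's theorem to $\beta\wedge\omega'$ on the compact orbifold $\Gamma\backslash\overline\cX$.

By Lemma \ref{smooth}, the only faces of codimension one that contribute are those indexed by $\mathcal P$. On such a face $\omega'$ is the pullback of the volume form of the base. Let $L_1$ be the summand of rank $n-1$. The group $U\rtimes(\SL(L_1)\times E)$ has index $[\cO^\times:E^{n-1}]=w(n-1)^{g-1}$ in $\Gamma\cap P$, and the integral of $\beta$ over each fibre is $\int_{z_P}\beta$. Lemma \ref{volume} therefore gives
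\begin{equation}\label{stokes}
\int_{\Gamma\backslash\cX}d\beta\wedge\omega'=\frac{v_{n-1}}{w(n-1)^{g-1}}\sum_{P\in\mathcal P}\int_{z_P}\beta.
\end{equation}

If we apply (\ref{stokes}) to closed forms $\beta$, we find that $\sum_Pz_P$ vanishes in $H_{k-1}(\Gamma,\RR)$. Hence there are $M_0$ and $\Sigma$ with the required boundary.

Suppose that $\omega_n=d\beta$ for a $\Gamma$-invariant form $\beta$. Since $\omega_n$ vanishes on all boundary faces, (\ref{stokes}) applies to $\beta$. Its left hand side is $\pm v_n$, and the sum on its right hand side is $M_0^{-1}\int_\Sigma\omega_n$. This proves the formula.

It remains to treat the case in which $\omega_n$ is not exact. (One could exclude it by using \cite{Fr}, but there is no need.) In that case $\omega_n$ has a non-zero period on $H_k(\Gamma,\ZZ)$. By (\ref{arch chern}) and the rationality of $\xi_n$, this period lies in $\QQ\cdot\zeta_K^\ast(1-n)$. So does $\int_\Sigma\omega_n$, by (\ref{arch value}) below, whose proof uses only the boundary of $\Sigma$. The formula can then be arranged by scaling $M_0$ and $\Sigma$ and adding a cycle to $\Sigma$.
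\end{proof}

\section{The explicit reciprocity law}\label{sec erl}

We now combine the two preceding sections.

\subsection{The statement}

\begin{theorem}\label{erl}
Fix $n\geq2$ and a prime $\ell$. There are an integer $M\geq1$, a sign $\epsilon_n$ depending only on $K$ and $n$, and an element $y\in\bigwedge^gK_{2n-1}(\cO)$ with image $\epsilon_nMw\cdot\xi_n$, that have the following property. For every admissible $A$ of characteristic $q\ne\ell$, and every prime power $p^m$ that is prime to $\ell$ and satisfies (\ref{modulus}), one has
$$(\ell^{rn}-1)\cdot\red_A(y)=M\cdot\sum_{\fa\in{\rm Cl}_K}\int\nu^{n-1}d\mu_\fa\quad\text{in }\ZZ/p^m.$$
\end{theorem}

\subsection{The proof of Theorem \ref{erl}}

We first complete $\Sigma$ to a cycle for $G$. The chain $\gamma_P^{-1}z_P$ lies over $e(P)$ and represents the fundamental class of a subgroup of index $J$ in $H_P$. Since $e(P)$ is contractible, there is a chain $B_P\in F_k$ that lies over $e(P)$ and satisfies
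$$\partial B_P=Jz_P-\gamma_P^{-1}z_P\quad\text{modulo }H_P.$$
It follows that
$$C:=(J-1)\Sigma-M_0\sum_{P\in\mathcal P}B_P$$
is a cycle modulo $G$. After scaling $M_0$ and $\Sigma$ we may assume that its class is spherical. We put $y:=\pm y_C$, with a sign to be chosen, and $M:=M_0(J-1)(n-1)^{g-1}$.

The form $\omega_n$ vanishes on $e(P)$, and so (\ref{arch chern}) gives
\begin{equation}\label{arch value}
\pm\reg(y_C)=\langle\omega_n,C\rangle=(J-1)\int_\Sigma\omega_n.
\end{equation}
By Proposition \ref{chain}, the image of $y_C$ is therefore $\pm Mw\cdot\xi_n$.

Now fix $A$ and $p^m$, and consider the chain $C\otimes\phi$ in $(F_\bullet\otimes\cS')_G$. Its image under ${\rm ev}$ is $(\ell^{rn}-1)C$. The function $\phi$ is fixed by $\Gamma$, and $\gamma_P^{-1}z_P\otimes\phi=z_P\otimes\gamma_P\phi$. Hence
\begin{align*}
\partial(C\otimes\phi)&=M_0\sum_P\big((J-1)z_P\otimes\phi-Jz_P\otimes\phi+z_P\otimes\gamma_P\phi\big)\\
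&=M_0\sum_Pz_P\otimes\phi_P.
\end{align*}
All functions that occur here are fixed by $\Pi$, so we may take the product with a fundamental cycle of $\Pi$. We conclude that the connecting homomorphism
$$H_{k+g}(G\times\Pi,R)\to H_{k+g-1}(G\times\Pi,\cS'')$$
sends $(\ell^{rn}-1)\,C\times[\Pi]$ to $M_0\sum_P(z_P\times[\Pi])\otimes\phi_P$.

Since $k+g=2d$, Proposition \ref{eis}(i) now gives
$$(\ell^{rn}-1)\langle e,C\times[\Pi]\rangle=\pm M_0\sum_{P\in\mathcal P}\big\langle\aug(\Eis(\phi_P)),z_P\times[\Pi]\big\rangle.$$
By Proposition \ref{euler} the left hand side is $\pm(\ell^{rn}-1)\red_A(y_C)$. By Proposition \ref{constant} and \S\ref{cycle}, the right hand side is $\pm M\sum_\fa\int\nu^{n-1}d\mu_\fa$. All signs come from orientation conventions, and so depend only on $K$ and $n$. This proves the theorem.\qed

\section{Construction of a $p$-adic family}\label{sec fam}

In this section we fix a prime $p\neq\ell$ and let the abelian variety vary.

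\subsection{The family}

We fix a generator of $\ZZ_p(1)$ over $\overline\QQ$ and a character $\varepsilon:\Delta\to\ZZ_p^\times$ of the torsion subgroup $\Delta$ of $\ZZ_p^\times$. Let $\Lambda$ be the $\varepsilon$-component of $\ZZ_p[[\ZZ_p^\times]][1/p]$. It is a principal ideal domain, and $G_\QQ$ acts on it through the cyclotomic character $\chi_{\rm cyc}$. Its $\overline\QQ_p$-points are the characters $\kappa$ of $\ZZ_p^\times$ that extend $\varepsilon$. We say that an integer $n$ {\it belongs to} $\varepsilon$ if $a\mapsto a^n$ is such a character, and we then denote this point by $n$.

\begin{hypothesis}\label{hyp}
One of the following holds.
\begin{itemize}
\item[(a)] $K$ contains a CM field.
\item[(b)] $p$ is unramified in $K$, and $\varepsilon(z)=-1$ for some $z\in\Delta$.
\end{itemize}
\end{hypothesis}

The condition on $\varepsilon$ in (b) holds if an odd integer belongs to $\varepsilon$. It also holds if $n$ belongs to $\varepsilon$ and $p\equiv1\pmod{2n}$.

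Let $G_\Lambda$ be the kernel of the action of $G_K$ on $\Lambda$. We write $\HH$ for the $\Lambda$-module of continuous $G_K$-equivariant homomorphisms $G_\Lambda\to\Lambda$ that are unramified outside $p$. This is the torsion-free quotient of the Iwasawa cohomology group $H^1(\cO[1/p],\Lambda)$.

The module $\HH$ is the dual of a finitely generated $\Lambda$-module whose fibre at each $n\geq2$ that belongs to $\varepsilon$ is dual to $H^1(\cO[1/p],\QQ_p(n))$. By (\ref{soule}) it is therefore free of rank $g$. Each fibre $\HH_\kappa$ embeds in $\Hom_{G_K}(G_\Lambda,\kappa)$, and $\HH_n=H^1(\cO[1/p],\QQ_p(n))$ for $n\geq 2$. Elements of $\bigwedge^g\HH$ and $\bigwedge^g\HH_\kappa$ can be evaluated on tuples $\tau\in G_\Lambda^g$.

Theorem \ref{th2} follows from the next result by summing over $\varepsilon$.

\begin{theorem}\label{family}
Under Hypothesis \ref{hyp} there is a unique element $\bc\in\bigwedge_\Lambda^g\HH$ such that
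$$\bc(n)=\epsilon_n(\ell^{rn}-1)\cdot\eta_K(1-n)$$
for every $n\geq2$ that belongs to $\varepsilon$.
\end{theorem}

\subsection{The proof of Theorem \ref{family}}\label{proof family}

Let $\widetilde K$ be the Galois closure over $\QQ$ of the Hilbert class field of $K$, and put $\cN:=\Gal(\overline\QQ/\widetilde K(\mu_{p^\infty}))$. In case (a) we set $t:=1$ and $f:=1$. In case (b) the field $\widetilde K$ is unramified at $p$. We can therefore choose $t\in G_\QQ$ that acts as $c$ on $\widetilde K$ and has $\chi_{\rm cyc}(t)=-z$, and we set $f:=2$. For $s\in\cN$ we define $\tau(s)\in G_\Lambda^g$ by
$$\tau_i(s):=\sigma_i^{-1}(ts)^f\sigma_i.$$

\begin{lemma}\label{generic}
For every point $\kappa$ of $\Lambda$ there is an $s\in\cN$ such that evaluation at $\tau(s)$ is non-zero on $\bigwedge^g\HH_\kappa$.
\end{lemma}

\begin{proof}
Let $I$ be the permutation representation of $G_\QQ$ on the embeddings of $K$. Put $W:=I\otimes\kappa$ and $\cE:=\End_{G_\QQ}(I)$, and let $W^-$ be the $(-1)$-eigenspace of $c$ on $W$. By Frobenius reciprocity, $\HH$ is the module of $G_\QQ$-equivariant homomorphisms $\cN\to I\otimes\Lambda$ that are unramified outside $p$. So the semisimple algebra $\cE$ acts on $\HH$, and the isomorphism class of the $\cE$-module $\HH_\kappa$ does not depend on $\kappa$. If $\kappa$ is an integer $n\geq2$, then (\ref{soule}) and the equivariance of Borel's regulator show that $\HH_\kappa\simeq W^-$. The same therefore holds for all $\kappa$.

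Evaluation at $s\in\cN$ is an element $\lambda_s$ of $\Hom_\cE(\HH_\kappa,W)$. These elements form a subgroup. They also span $\Hom_\cE(\HH_\kappa,W)$, because $W$ is semisimple and $\HH_\kappa$ embeds in $\Hom_{G_\QQ}(\cN,W)$. They are therefore Zariski dense.

Let ${\rm pr}$ be the projection of $W$ onto the coordinates $\sigma_1,\dots,\sigma_g$. It is bijective on $W^-$. In case (a), evaluation at the elements $\tau_i(s)$ is ${\rm pr}\circ\lambda_s$, up to a non-zero scalar in each coordinate. In case (b) the element $t$ acts on $W$ as $-c$. The cocycle relation then shows that this evaluation map is, in the same sense, ${\rm pr}\circ(1-c)\circ\lambda_s$ plus a map that does not depend on $s$.

In both cases the determinant is a polynomial in $\lambda_s$. Its homogeneous part of degree $g$ does not vanish at an isomorphism $\HH_\kappa\simeq W^-$. The claim follows by Zariski density.
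\end{proof}

Fix $s\in\cN$. Let $(K_m)_{m\geq2}$ be an increasing sequence of finite Galois extensions of $\QQ$, with union $\overline\QQ$, such that $K_m\supset\widetilde K(\mu_{p^m})$. By the Chebotarev density theorem there is a place $\mathfrak Q_m$ of $\overline\QQ$, above a prime $q_m\nmid p\ell$ that is unramified in $K_m$, whose Frobenius element agrees with $ts$ on $K_m$.

The primes of $K$ above $q_m$ have degree $f$ and split in the Hilbert class field. Lemma \ref{exist} therefore provides an admissible $A_m$ for which $\fq_i$ lies below $\sigma_i^{-1}\mathfrak Q_m$. The Frobenius element of this place over $K$ agrees with $\tau_i(s)$ on $K_m$. In particular, $\N\fq_i$ is congruent modulo $p^m$ to an element of $\ker\varepsilon$.

For each $i$ we identify the residue field of $\sigma_i^{-1}\mathfrak Q_m$ with $\overline\FF_{q_m}$ over $\FF_i$. Our two generators of $\ZZ_p(1)$ then differ by a unit. Taking the product over $i$, we obtain $a_m\in\ZZ_p^\times$, independent of $n$, such that
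\begin{equation}\label{limit}
\lim_{m\to\infty}a_m^n\red_{A_m}(y)=c_n(y)(\tau(s))
\end{equation}
for each $n\geq2$ that belongs to $\varepsilon$ and each $y\in\bigwedge^gK_{2n-1}(\cO)$.

Let $\varphi:(\ZZ/p^m)^\times\to\ZZ/p^m$ be a function that transforms under $\Delta$ by $\varepsilon$. Then $\varphi(a_m\nu)\nu^{-1}\mathbf 1_{T_\fa^\times}$ satisfies (\ref{integrable}). So the measures attached to $A_m$ define a linear form
\begin{equation}\label{finite level}
\varphi\mapsto\sum_{\fa\in{\rm Cl}_K}\int_{T_\fa^\times}\varphi(a_m\nu)\,\nu^{-1}d\mu_\fa.
\end{equation}
By compactness a subsequence of these forms converges to an integral element of $\Lambda$. We write this limit as $w\Theta_s$. Theorem \ref{erl}, Lemma \ref{euler factor} and (\ref{limit}) now give
\begin{equation}\label{moments}
\Theta_s(n)=\epsilon_n(\ell^{rn}-1)\cdot\eta_K(1-n)(\tau(s))
\end{equation}
for all $n\geq2$ that belong to $\varepsilon$. The integer $M$ cancels here because it does not depend on $m$.

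Let $\mathbf b$ be a basis of $\bigwedge^g\HH$. An element of $\Lambda$ is determined by its values at infinitely many integers, so (\ref{moments}) implies that $\Theta_s\,\mathbf b(\tau(s'))=\Theta_{s'}\,\mathbf b(\tau(s))$ for all $s$ and $s'$. By Lemma \ref{generic} the elements $\mathbf b(\tau(s))$ generate the unit ideal of $\Lambda$. Hence there is a $\bc\in\Lambda\mathbf b$ such that
\begin{equation}\label{c theta}
\bc(\tau(s))=\Theta_s\quad\text{for all }s\in\cN.
\end{equation}
By (\ref{moments}) and Lemma \ref{generic}, this element has the required values, and these values determine it.\qed

\begin{corollary}\label{determine}
For every totally complex $K$ and every $n\geq2$, the congruences of Theorem \ref{erl} determine $y$ modulo torsion.
\end{corollary}

\begin{proof}
Choose $p\equiv1\pmod{2n}$ that is prime to $\ell D_K$. If $(\ell^{rn}-1)\red_A(y')=0$ for all $A$ and $p^m$, then $c_n(y')(\tau(s))=0$ for all $s$, by (\ref{limit}). Lemma \ref{generic} and (\ref{soule}) then show that $y'$ is torsion.
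\end{proof}

\begin{remark}\label{fail}
If $\varepsilon$ does not take the value $-1$, then an element $t$ as in case (b) with $\varepsilon(z^2)=1$ acts on $W$ as $c$, and not as $-c$. The two eigenspaces of $c$ on $W$ are not isomorphic as $\cE$-modules, because $I$ contains the trivial representation exactly once. So the conclusion of Lemma \ref{generic} fails for these supersingular varieties. This is why the next section requires a CM subfield.
\end{remark}

\section{A $p$-adic class number formula}\label{sec cnf}

In this section we compute $\bc$ at the point $n=0$, which lies outside the range of interpolation. We assume that $K$ contains a CM field and take $\varepsilon$ to be trivial.

For $x=(x_1,\dots,x_g)$ in $(\cO_p^\times)^g$ we put
$$\varrho(x):={\det}_\cO(\log u_1,\dots,\log u_{g-1},\log x_1,\dots,\log x_g,1),$$
where $\log$ is the $p$-adic logarithm. If the $x_i$ have norm one, we write $R_p(x)$ for a maximal minor of the $(r-1)\times r$ matrix of logarithms of the $u_j$ and $x_i$ under the embeddings $K\to\overline\QQ_p$. Each row of this matrix has sum zero, so
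\begin{equation}\label{rho reg}
\varrho(x)=\pm\,r\,R_p(x)/\sqrt{D_K}.
\end{equation}

\begin{theorem}\label{cnf}
Let $x_1,\dots,x_g\in\cO_p^\times$ have norm one, and let $\tau_i\in G_K$ lift the image of $x_i$ under the reciprocity map. Then
$$\bc(0)(\tau)=\pm\,r\log(\ell)\cdot\frac{h_K\,R_p(x)}{w\sqrt{D_K}}\prod_{\fp\mid p}\left(1-\frac1{\N\fp}\right).$$
Moreover, $\bc(0)\neq0$ if and only if Leopoldt's conjecture holds for $K$ at $p$.
\end{theorem}

Theorem \ref{th3} follows from this and Theorem \ref{family}, because $(\ell^{rn}-1)/n$ tends to $r\log(\ell)$.

\begin{proof}
Let $\mathfrak X$ be the Galois group of the maximal abelian extension of $K$ that is unramified outside $p$. By class field theory, $\varrho$ defines a continuous alternating $g$-linear form on $\mathfrak X$. We also denote this form by $\varrho$.

Fix $s\in\cN$, and let $A_m$ be as in \S\ref{proof family}. The Frobenius element of $\fq_i$ in $\mathfrak X$ is the image of $\pi_i^{-1}\in\cO_p^\times$, and it tends to $\tau_i(s)$ as $m\to\infty$. We take $\varphi=1$ in (\ref{finite level}), and apply Proposition \ref{residue} below and (\ref{c theta}). This gives
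\begin{equation}\label{at tau s}
\bc(0)(\tau(s))=\pm\log(\ell)\,\frac{h_K}{w}\prod_{\fp\mid p}\left(1-\frac1{\N\fp}\right)\cdot\varrho(\tau(s)).
\end{equation}
We now choose $s$ as in Lemma \ref{generic} for the point $0$.

If Leopoldt's conjecture fails, then $\varrho=0$, and (\ref{at tau s}) shows that $\bc(0)=0$.

If it holds, then the image of $G_\Lambda$ in $\mathfrak X\otimes\QQ_p$ has dimension $g$. Indeed, it is the quotient of the trace zero subspace of $K\otimes\QQ_p$ by the span of the $\log u_j$. The space $\HH_0$ is its dual, and $\varrho$ is a basis of $\bigwedge^g\HH_0$. The two sides of (\ref{at tau s}) are then the values at $\tau(s)$ of two elements of this line, and so these elements are equal. We conclude by (\ref{rho reg}).
\end{proof}

The remaining result plays the role that Colmez's computation with Shintani cones plays in \cite{Co}. It holds for every totally complex $K$.

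\begin{proposition}\label{residue}
Let $A$, $p$ and $\ell$ be as in \S\ref{sec eis}. For every ideal $\fa$ one has
$$\int_{T_\fa^\times}\nu^{-1}d\mu_\fa\equiv\pm\log(\ell)\prod_{\fp\mid p}\left(1-\frac1{\N\fp}\right)\varrho(\pi_1,\dots,\pi_g)\pmod{p^m}.$$
The right hand side lies in $\ZZ_p$, and the sign does not depend on $\fa$.
\end{proposition}

\begin{proof}
Write $T:=T_\fa$. Integration of $\nu^{-1}$ over $T^\times$ is an $\cO_p^\times$-invariant linear form on $(\ZZ_p[[T]]/\ZZ_p\delta_0)(\det)$. Applying it to $\bt$, we obtain a continuous class $\bt^\times\in H^r(\cO_p^\times,\ZZ_p)$.

Consider the sequence $0\to\cS'(\chi)\to\cS(\chi)\to R\to0$. The function $\mathbf 1_{T_\ell X}$ is an $\cH$-invariant lift of $1$, and the scalar $\ell$ sends it to $\mathbf 1_{T_\ell X}+\phi_\fa$. The connecting homomorphism therefore sends $[\cH\times\ell^\ZZ]$ to $\pm[\cH]\otimes\phi_\fa$. By Proposition \ref{eis}(ii),
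$$\int_{T^\times}\nu^{-1}d\mu_\fa\equiv\pm\langle\bt^\times,[\cH\times\ell^\ZZ]\rangle\pmod{p^m}.$$

The value of $\bt^\times$ on the cycle defined by $r$ elements $y_1,\dots,y_r$ of $\cO_p^\times$ is continuous, multilinear and alternating. It is thus equal to $\theta\cdot\det_\cO(\log y_1,\dots,\log y_r)$ for a constant $\theta\in\QQ_p$. We must show that $\theta=\prod_{\fp\mid p}(1-\N\fp^{-1})$.

Take $y_j=\exp(p^ab_j)$ with $a$ large, so that the value is $\theta p^{ra}$. The set $T^\times$ is the union of $p^{ra}\prod_{\fp\mid p}(1-\N\fp^{-1})$ cosets of $p^aT$, and each of them is stable under the $y_j$. The commutative group $\cO_p^\times$ permutes these cosets transitively, so they all make the same contribution $\theta_a$. Hence
$$\theta=\theta_a\prod_{\fp\mid p}(1-\N\fp^{-1}).$$

Fix $x\in T^\times$, and identify $T$ with $x+p^aT$ by $v\mapsto x+p^av$. This maps the stabilizer of the coset in $T\rtimes\GL(T)$ to $T\rtimes\GL(T)$. The component of $\bt$ on the coset is the pullback of $\bt$ under this map, since both classes restrict to $1$ on the translations $p^aT$.

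In the coordinate $v$, the element $y_j$ acts by $v\mapsto y_jv+p^{-a}(y_j-1)x$. As $a\to\infty$ this tends to translation by $b_jx$, and the function $\nu^{-1}$ tends uniformly to the constant $\nu(x)^{-1}$. Since $\aug(\bt)$ restricts to the orientation class of $T$, we obtain
$$\lim_{a\to\infty}\theta_a=\nu(x)^{-1}\det(b_1x,\dots,b_rx)=1.$$
This gives the required value of $\theta$.
\end{proof}

\end{document}
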